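# Explicit triangle-free graphs with independence number $n^{1/2+o(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct strongly explicit triangle-free graphs on $n$ vertices with independence number $n^{1/2+o(1)}$. This gives the constructive bound $r(3,t)\ge t^{2-o(1)}$, whose exponent is optimal. The best previous explicit exponent was $3/2$, due to Alon (1994). The same construction attains the optimal exponent in the Erdős–Rogers problem for $K_s$ and $K_{s+1}$. We also give a deterministic polynomial-time construction for $r(5,t)\ge t^{3-\varepsilon}$, improving the recent exponent $20/11-\varepsilon$.

## 1. Introduction

The Ramsey number $r(s,t)$ is the least $n$ such that every $n$-vertex graph contains $K_s$ or an independent set of size $t$. For fixed $s$ we now know that $r(s,t)=t^{s-1+o(1)}$. The lower bound is due to Erdős [E61] for $s=3$, to Mattheus and Verstraete [MV] for $s=4$, and to Bradač [B] in general. All these proofs use randomness, and it is an old problem to match them by explicit graphs.

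A family of $n$-vertex graphs is *polynomial-time* if a deterministic algorithm outputs the graph in time $n^{O(1)}$. It is *strongly explicit* if adjacency can be decided from $n$ and the indices of two vertices in deterministic time $(\log n)^{O(1)}$.

### Previous results

For $s=3$, explicit bounds $r(3,t)=\Omega(t^c)$ were obtained with $c=1.13$ by Erdős [E66], with $c=1.29$ by Chung, Cleve and Dagum [CCD], and with $c=3/2$ by Alon [A]. Alon's exponent has remained the best known; see [IM]. It is also the limit of the usual eigenvalue method, because every triangle-free graph has Lovász number $\Omega(n^{2/3})$. This follows from the Kashin–Konyagin bound (see [A]) and the inequality $\vartheta(G)\vartheta(\overline G)\ge n$.

Kostochka, Pudlák and Rödl [KPR] obtained the exponents $8/5$, $5/3$ and $2$ for $s=4,5,6$. Han, Ihringer and Van Maldeghem [HIV] obtained $5/3$ for $s=4$. For $s=5$, Kandasamy, Zhou and Segal [KZS] obtained $7/4$ by a direct construction and $20/11-\varepsilon$ in polynomial time. Ihringer and Mattheus [IM] were the first to exceed exponent $2$, at $s=33$, and they asked for such constructions for small $s$. Verbeken [V] exceeded $2$ at $s=16$, and obtained the exponent $(\frac12+o(1))s/\log_2s$ for large $s$.

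### New results

**Theorem 1.** *For every $s\ge2$ there are a constant $C_s$ and a strongly explicit family of $K_{s+1}$-free graphs, one on $n$ vertices for each large $n$, in which every set of at least*
$$\sqrt n\,\exp\!\big(C_s(\log n)^{2/3}(\log\log n)^{1/3}\big)$$
*vertices contains $K_s$. In particular, taking $s=2$, strongly explicit graphs show that*
$$r(3,t)\ge t^2\exp\!\big(-O((\log t)^{2/3}(\log\log t)^{1/3})\big)=t^{2-o(1)}.$$

The exponent $1/2$ is optimal for every $s$. Indeed, a $K_{s+1}$-free graph has a neighbourhood or an independent set of size at least $\sqrt n-1$, and both are $K_s$-free. For this problem of Erdős and Rogers, Alon and Krivelevich [AK] gave explicit graphs with threshold $n^{1-\varepsilon(s)}$. Random constructions reach $O_s(\sqrt{n\log n})$ [MSV].

**Theorem 2.** *For every $\varepsilon>0$ there is a deterministic algorithm that, given a large integer $t$, outputs in time polynomial in $t$ a $K_5$-free graph with at least $t^{3-\varepsilon}$ vertices and independence number less than $t$.*

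Before [B], no exponent larger than $3$ was known for $r(5,t)$ by any method. The tools used for Theorem 2 also give the following.

**Theorem 3.** *For every $s\ge3$, Theorem 2 holds with $K_s$ in place of $K_5$ and with the exponent $3$ replaced by $\beta_s=\frac1{s-1}\sum_{i=2}^s\lceil\log_2i\rceil$.*

The table compares exponents, ignoring $\varepsilon$ and $o(1)$ terms. Our entries for $s\ge5$ are polynomial-time constructions, and we do not claim that they are strongly explicit.

| $s$ | 3 | 4 | 5 | 6–15 | 16 | 33 |
|---|---|---|---|---|---|---|
| previous | $3/2$ | $5/3$ | $20/11$ | $2$ | $2.05$ | $3.33$ |
| this paper | $2$ (optimal) | $2$ | $3$ | $\ge3$ | $3.26$ | $4.21$ |

The optimal exponent $s-1$ remains open for explicit graphs when $s\ge4$. So does the question of Alon and Pudlák [AP] whether $t^{\Omega(s)}$ can be achieved explicitly.

### Method

We cover the vertex set by large blocks, with each vertex in few blocks. In each block we place a blow-up of a small graph $H$ that has only a weak Ramsey property. Constructions of this kind are known with *random* maps from the blocks to $V(H)$ [DR, MV], and [HHKP] overlays random blow-ups in a related way.

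Our main tool, Lemma 4, replaces the random maps by folded Reed–Solomon encodings. Its proof combines the polynomial method for Kakeya sets and mergers [D, DW] with the Frobenius argument of Guruswami and Rudra [GR] and of Guruswami, Umans and Vadhan [GUV].

We then delete edges to destroy the cliques that use several blocks, and show that the deleted pairs cannot fill a large complete bipartite graph. For Theorem 1 the blocks are lines, as in the construction of Ruzsa and Szemerédi [RS], and the deletion is controlled by the norm-graph theorem of Kollár, Rónyai and Szabó [KRS].

## 2. Labelled block systems

Let $q$ be a power of $2$, let $D\ge2$ divide $q-1$, and let $\gamma\in\mathbb F_q^*$ have order $D$. Let $\Sigma$ be a set of representatives for the cosets of $\langle\gamma\rangle$ in $\mathbb F_q^*$. Then $|\Sigma|=(q-1)/D$, and $\sigma\mapsto\sigma^D$ is injective on $\Sigma$. Let $d,e,\Delta$ be positive integers.

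A *block system* is a finite set $V$ in which each $x\in V$ is given

- a vector $g_x\in\mathbb F_q[T]^d$ of polynomials of degree at most $\Delta$, and
- a polynomial $f_x\in\mathbb F_q[X]$ of degree less than $D$.

For $\tau\in\mathbb F_q$ and $u\in\mathbb F_q^d$, the *block* $B(\tau,u)$ is $\{x\in V:g_x(\tau)=u\}$, and $\tau$ is its *slope*. Blocks with different indices are regarded as different. So there are $q^{d+1}$ blocks, and each element lies in exactly $q$ of them. **We require $x\mapsto f_x$ to be injective on every block.**

A block is *active* if its slope is $\sigma^D$ for some $\sigma\in\Sigma$. The *label* of an element $x$ in such a block is
$$\ell_\sigma(x)=\big(f_x(\sigma),f_x(\gamma\sigma),\dots,f_x(\gamma^{e-1}\sigma)\big)\in\mathbb F_q^e .$$

**Lemma 4.** *Let $K$ be a power of $2$ with $D^2(\Delta d+e)\le K\le q$, and put $\delta=q^{-1}K^{-d-e}$. Let $m\ge1$, and let $S\subseteq V$ satisfy $|S|>2mq^{d+e+1}$. Then there is an active block $B$ in which at least $\delta q^e$ labels are each taken by at least $m$ elements of $S\cap B$.*

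*Proof.* **Step 1: cleaning.** A *class* is the set of elements of one active block that have one given label. As long as possible, delete from $S$ the remaining elements of a block that contains at least one but fewer than $q^e$ of them, or of a class that contains at least one but fewer than $m$ of them.

Each block or class is emptied at most once, so at most $q^{d+1}q^e+q^{d+1}q^em<|S|$ elements are deleted. Let $S'\ne\varnothing$ be what remains. Every block that meets $S'$ contains at least $q^e$ elements of $S'$, and every class that meets $S'$ contains at least $m$.

It suffices to find an active block in which $S'$ takes at least $\delta q^e$ labels. Suppose there is none.

**Step 2: interpolation.** Put $h=q/K$ and
$$Y=\{g_x(\sigma^D):x\in S',\ \sigma\in\Sigma\},\qquad P=\{(g_x(\sigma^D),\ell_\sigma(x)):x\in S',\ \sigma\in\Sigma\}.$$
By our supposition,
$$|P|<q\,|Y|\,\delta q^e=K^{-d}|Y|\,h^e.$$

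Choose independent uniformly random $h$-subsets $T_1,\dots,T_d$ of $\mathbb F_q$. The grid $T_1\times\dots\times T_d$ contains any given point with probability $K^{-d}$. So we can fix a grid whose intersection $Y_0$ with $Y$ has size at least $K^{-d}|Y|$. For $u\in Y_0$, let $L_u(y)$ be the polynomial of degree less than $h$ in each of $y_1,\dots,y_d$ that equals $1$ at $u$ and $0$ on the rest of the grid.

Consider the polynomials
$$F(y,z)=\sum_{u\in Y_0}L_u(y)F_u(z),$$
where each $F_u\in\mathbb F_q[z_1,\dots,z_e]$ has degree less than $h$ in each variable. There are $|Y_0|h^e>|P|$ free coefficients. Hence we can choose the $F_u$, not all zero, so that $F$ vanishes on $P$.

For $x\in S'$, the univariate polynomial on the left of (1) below vanishes on $\Sigma$. Its degree is at most
$$(h-1)D(\Delta d+e)\le (q-K)/D<|\Sigma|.$$
Therefore
$$F\big(g_x(X^D),f_x(X),f_x(\gamma X),\dots,f_x(\gamma^{e-1}X)\big)=0\quad\text{in }\mathbb F_q[X],\ \text{for all }x\in S'.\tag{1}$$

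**Step 3: evaluation outside $\mathbb F_q$.** Choose $u\in Y_0$ with $F_u\ne0$. Choose $x_0\in S'$ such that $g_{x_0}$ takes the value $u$. Since $F(u,z)=F_u(z)\ne0$, some monomial in $z$ has a nonzero coefficient $c(T)\in\mathbb F_q[T]$ in $F(g_{x_0}(T),z)$. The degree of $c(X^D)$ is at most $(h-1)D\Delta d<q-1$.

The polynomial $X^{q-1}-\gamma$ has $q-1$ distinct roots in $\overline{\mathbb F}_q$, so it has a root $\theta$ with $c(\theta^D)\ne0$. From $\theta^q=\gamma\theta$ we get $\theta^{q^i}=\gamma^i\theta$ for all $i$. This has three consequences:

- $\theta$ has degree exactly $D$ over $\mathbb F_q$;
- $\tau=\theta^D$ satisfies $\tau^q=\tau$, so $\tau\in\mathbb F_q$;
- $f(\gamma^i\theta)=f(\theta)^{q^i}$ for every $f\in\mathbb F_q[X]$.

Put $u_1=g_{x_0}(\tau)$. Since $c(\tau)\ne0$, the polynomial $F(u_1,z)$ is nonzero. Its degree in each variable is less than $q$, so
$$\Phi(Z)=F(u_1,Z,Z^q,\dots,Z^{q^{e-1}})$$
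is a nonzero polynomial of degree less than $q^e$.

Substituting $X=\theta$ in (1) gives $\Phi(f_x(\theta))=0$ for every $x\in S'\cap B(\tau,u_1)$. The polynomials $f_x$ in this block are distinct and have degree less than $D$, so the values $f_x(\theta)$ are distinct. Thus the block contains fewer than $q^e$ elements of $S'$. But it contains $x_0$, which contradicts Step 1. ∎

## 3. Proof of Theorem 1

Fix $s\ge2$. We keep the notation of Section 2 and choose the parameters in §3.4.

### 3.1. The small graph

We use a Hamming-distance graph of the kind considered in [E66, AK]. Let $\nu$ be the least integer with $s^\nu\ge q^e$. Number the elements of $\mathbb F_q^e$ from $0$ to $q^e-1$ and write these numbers in base $s$. This embeds $\mathbb F_q^e$ in $\mathbb Z_s^\nu$. Let $H$ be the graph on $\mathbb F_q^e$ in which two words are adjacent if they agree in fewer than $\nu/s^2$ coordinates.

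**Lemma 5.** *The graph $H$ is $K_{s+1}$-free, and every set $U$ of at least $s^2q^{-e/(4s^5)}q^e$ vertices contains $K_s$.*

*Proof.* Among any $s+1$ words, in each coordinate some two agree. So some pair agrees in at least $\nu/\binom{s+1}2\ge\nu/s^2$ coordinates.

Let $\mu$ be the uniform measure on $\mathbb Z_s^\nu$. McDiarmid's inequality [M] says that a function that is $1$-Lipschitz for the Hamming distance exceeds its mean by at least $a$ with probability at most $\exp(-2a^2/\nu)$. Apply it to $\operatorname{dist}(\cdot,U)$ and to its negative. It follows that the set $W$ of words at distance at least $\rho$ from $U$ satisfies $\mu(U)\mu(W)\le\exp(-\rho^2/\nu)$.

Take $\rho=\nu/(2s^2)$. Since $\nu\ge(e\ln q)/s$, we get $\mu(U)\mu(W)\le q^{-e/(4s^5)}$. Since $s^\nu<sq^e$, we have $\mu(U)>sq^{-e/(4s^5)}$. Hence $\mu(W)<1/s$.

So there is a word $v$ such that none of the $s$ words $v+(i,\dots,i)$, $i\in\mathbb Z_s$, lies in $W$. These words differ from one another in every coordinate. For each of them, choose a word of $U$ at distance less than $\rho$. Any two of the chosen words agree in fewer than $2\rho=\nu/s^2$ coordinates, so they form a $K_s$. ∎

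### 3.2. Ordinary pairs of elements of norm one

Let $k\ge2$ divide $d$, and put $Q=q^d$ and $R=q^{d/k}$. Then $\mathbb F_q\subseteq\mathbb F_R\subseteq\mathbb F_Q$. Let $\operatorname{Nm}(b)=\prod_{i=0}^{k-1}b^{R^i}$ be the norm from $\mathbb F_Q$ to $\mathbb F_R$, and put
$$\mathcal N=\{b\in\mathbb F_Q:\operatorname{Nm}(b)=1\},\qquad|\mathcal N|=\frac{Q-1}{R-1}\ge \frac QR .$$
Call a pair $b,b'\in\mathcal N$ *ordinary* if $b\ne b'$ and the affine $\mathbb F_q$-line through $b$ and $b'$ contains no third point of $\mathcal N$.

We use the following theorem [KRS, Theorem 3.3].

> Let $a_{ij}$ and $b_i$ ($1\le i,j\le k$) be elements of a field, with $a_{ij}\ne a_{i'j}$ whenever $i\ne i'$. Then the system $\prod_{j=1}^k(x_j-a_{ij})=b_i$ ($1\le i\le k$) has at most $k!$ solutions.

Take $x_j=b^{R^{j-1}}$ and $a_{ij}=-c_i^{R^{j-1}}$. We find that, for distinct $c_1,\dots,c_k\in\mathbb F_Q$, at most $k!$ elements $b\in\mathbb F_Q$ give prescribed values to all of $\operatorname{Nm}(b+c_1),\dots,\operatorname{Nm}(b+c_k)$.

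**Lemma 6.** *Put $m_0=k!\,q^k$ and $m=s(2k)^sm_0$. If $A_1,\dots,A_s\subseteq\mathcal N$ each have at least $m$ elements, then there are $b_i\in A_i$ such that every pair $b_i,b_j$ with $i\ne j$ is ordinary.*

*Proof.* First let $w_1,\dots,w_k\in\mathcal N$ be pairwise non-proportional over $\mathbb F_q$. We claim that at most $m_0$ elements $b\in\mathcal N$ form an ordinary pair with none of them.

For such a $b$ there are $\lambda_i\in\mathbb F_q\setminus\{0,1\}$ with $\lambda_ib+(1-\lambda_i)w_i\in\mathcal N$. (If $b=w_i$, any $\lambda_i$ will do; note that $q\ge4$.) Equivalently,
$$\operatorname{Nm}(b+c_i)=\lambda_i^{-k},\qquad\text{where }c_i=(\lambda_i^{-1}-1)w_i .$$
The $c_i$ are nonzero multiples of pairwise non-proportional elements, so they are distinct. Each of the at most $q^k$ choices of $(\lambda_i)$ therefore allows at most $k!$ values of $b$. This proves the claim.

Now let $A\subseteq\mathcal N$ have at least $2m_0$ elements. Call $w\in\mathcal N$ *poor for $A$* if it forms an ordinary pair with fewer than $|A|/(2k)$ elements of $A$. If there were $k$ pairwise non-proportional poor elements, then more than $|A|/2\ge m_0$ elements of $A$ would form an ordinary pair with none of them. Hence at most $(k-1)(q-1)<m_0$ elements are poor for $A$.

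Choose $b_1\in A_1$ that is poor for none of $A_2,\dots,A_s$. Replace each of these sets by its elements that form an ordinary pair with $b_1$. Then choose $b_2$ in the same way, and so on. Every set has at least $m/(2k)^{s-1}\ge2sm_0$ elements throughout, so each choice is possible. ∎

### 3.3. The construction

Assume $d\le D$. Identify $\mathbb F_Q$ with $\mathbb F_q^d$ by choosing a basis, and write $b=(b^{(0)},\dots,b^{(d-1)})$. Put
$$V=\mathbb F_Q\times\mathcal N,\qquad g_{(a,b)}(T)=a+Tb,\qquad f_{(a,b)}(X)=\sum_{i=0}^{d-1}b^{(i)}X^i .$$
Within a block, $b$ determines $a$. So this is a block system with $\Delta=1$. Two distinct vertices lie in at most one common block.

**Definition.** Two vertices $(a,b),(a',b')\in V$ are adjacent in $G$ if

1. $a+\sigma^Db=a'+\sigma^Db'$ for some $\sigma\in\Sigma$,
2. for this $\sigma$, the labels $\ell_\sigma(a,b)$ and $\ell_\sigma(a',b')$ are adjacent in $H$, and
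3. the pair $b,b'$ is ordinary.

**Lemma 7.** *The graph $G$ is $K_{s+1}$-free.*

*Proof.* Let $(a_i,b_i)$, $i=1,2,3$, form a triangle. The $b_i$ are distinct by condition 3. Let $\tau_{ij}$ be the slope of the block containing vertices $i$ and $j$. Summing $a_j-a_i=\tau_{ij}(b_i-b_j)$ around the triangle gives
$$(\tau_{12}-\tau_{31})(b_1-b_2)+(\tau_{23}-\tau_{31})(b_2-b_3)=0 .$$
Since the pair $b_1,b_2$ is ordinary, the points $b_1,b_2,b_3$ are not collinear over $\mathbb F_q$. Hence $\tau_{12}=\tau_{23}=\tau_{31}$, and the triangle lies in one block.

It follows that every clique lies in the unique block containing any one of its edges. Its labels in that block form a clique of the same size in $H$. Now apply Lemma 5. ∎

**Lemma 8.** *Let $K$ and $\delta$ be as in Lemma 4, and let $m$ be as in Lemma 6. If $\delta\ge s^2q^{-e/(4s^5)}$, then every set $S$ of more than $2mq^{d+e+1}$ vertices of $G$ contains $K_s$.*

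*Proof.* By Lemmas 4 and 5, there are an active block $B$ and $s$ labels that form a clique in $H$, each taken by at least $m$ elements of $S\cap B$. Let $A_i$ be the set of second coordinates of the elements of $S\cap B$ with the $i$th label. Then $|A_i|\ge m$. Lemma 6 selects one vertex with each of these labels so that condition 3 holds for all pairs. Conditions 1 and 2 hold by construction. ∎

### 3.4. Parameters

Let $n$ be large and put $L=\log_2n$. Let $j=\lceil\log_2L\rceil$, and let $k$ be the least power of $2$ with $k^3j\ge L$. Set
$$q=2^{jk},\qquad D=2^j-1,\qquad K=2^{3j}=q^{3/k},\qquad e=16s^5k .$$
Then $D$ divides $q-1$. Let $d$ be the least multiple of $k$ with $q^{d(2-1/k)}\ge n$. Then $|V|\ge Q^2/R\ge n$.

By the minimality of $d$, and since $L/k\le k^2j$,
$$djk\le\frac L{2-1/k}+k^2j\le \frac L2+2k^2j .$$
Hence $q^d\le\sqrt n\,q^{2k}$ and $d\le k^2/2+2k\le k^2$.

As $n\to\infty$ we have $k\to\infty$ and $k^2=o(L)$, while $D\ge L-1$. So for large $n$ we have $d+e\le D$, and therefore $D^2(d+e)\le K\le q$. Also, for large $n$,
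$$\delta=q^{-1-3(d+e)/k}\ge q^{-1-3k-48s^5}\ge s^2q^{-4k}=s^2q^{-e/(4s^5)} .$$
Thus Lemma 8 applies. Since $m\le q^{3k}$ for large $n$, its threshold satisfies
$$2mq^{d+e+1}\le\sqrt n\;q^{O_s(k)}=\sqrt n\;2^{O_s(k^2j)},\qquad k^2j=O\big(L^{2/3}(\log L)^{1/3}\big).$$
So every $n$-vertex induced subgraph of $G$ has the two Ramsey properties stated in Theorem 1.

### 3.5. Strong explicitness

Each of the following steps takes deterministic time $(\log n)^{O(1)}$.

*Fields.* Construct $\mathbb F_Q=\mathbb F_2(\xi)$ by Shoup's algorithm [S], which finds an irreducible polynomial over $\mathbb F_2$ of a given degree in deterministic time polynomial in that degree. Find the subfields by linear algebra, and use $1,\xi,\dots,\xi^{d-1}$ as the basis over $\mathbb F_q$. Find a generator $\gamma$ of $\mathbb F_{2^j}^*$ by trying its $O(L)$ elements.

*The set $\Sigma$.* We have $(q-1)/D\equiv k\pmod D$, where $D$ is odd and $k$ is a power of $2$. So $D$ and $(q-1)/D$ are coprime, and we may take $\Sigma$ to be the subgroup of $\mathbb F_q^*$ of order $(q-1)/D$. The map $\sigma\mapsto\sigma^D$ permutes $\Sigma$, and its inverse is a power map.

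*Vertices.* The elements $(1+w_1\xi+\dots+w_{k-1}\xi^{k-1})^{R-1}$ with $w_i\in\mathbb F_R$ are $Q/R$ distinct members of $\mathcal N$. So the tuples $(a,w_1,\dots,w_{k-1})$ index $Q^2/R\ge n$ vertices. Keep the first $n$.

*Adjacency.* Given two vertices with $b\ne b'$, compute $\tau=(a'-a)/(b-b')$ and test whether $\tau\in\Sigma$. If so, recover $\sigma$ and compare the labels. Finally, the pair $b,b'$ is ordinary exactly when the greatest common divisor of
$$\prod_{i=0}^{k-1}\big(b^{R^i}+T(b'-b)^{R^i}\big)-1\qquad\text{and}\qquad T^q-T$$
has degree $2$. The first polynomial has degree $k$, and $T^q$ can be reduced modulo it by repeated squaring.

This completes the proof of Theorem 1. ∎

## 4. Larger cliques

### 4.1. Common setup

Fix a rational $\beta>1$ and integers $M,p,d\ge2$. Put $e=10p$ and $\Delta=\lceil\beta M\rceil$. Fix $D=2^j-1\ge\beta d$, and fix a power of two $K\ge D^2(\Delta d+e)$. In this section all of these are constants, and $q$ is a sufficiently large power of $2^j$. In particular, $\delta\ge q^{-2}$ in Lemma 4.

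For a set $A$ of elements of a block system, define
$$c(A)=\sum_{B}\max(|A\cap B|-1,0)=q|A|-\#\{\text{blocks meeting }A\}.$$
The second expression shows that if $A'\subseteq A$ and $Z\cap A=\varnothing$, then
$$c(A\cup Z)-c(A)\ge c(A'\cup Z)-c(A').\tag{2}$$

**Lemma 9.** *In deterministic time $q^{O(1)}$ one can construct a block system with $|V|=\Omega(q^{\beta(d-1)})$ such that*
$$c(A)\le\beta(|A|-1)\qquad\text{for all }A\subseteq V\text{ with }1\le|A|\le M.\tag{3}$$

*Proof.* Put $N=\lfloor\frac14(q^{d-1}/M^2)^\beta\rfloor$. Identify the set of all possible vectors $g$ with a field $\mathbb K$ of order $q^{d(\Delta+1)}\ge N$. Take $N$ elements $x\in\mathbb K$ and put $g_x=\pi(x)$, where $\pi\in\mathbb K[X]$ is a uniformly random polynomial of degree less than $M$. Any $M$ of the $g_x$ are independent and uniform.

Fix a set $A$ of size $a$ with $2\le a\le M$, and put $c_0=\lfloor\beta(a-1)\rfloor+1\le\Delta+1$. Suppose $c(A)\ge c_0$. By taking a spanning tree on each nonempty set $A\cap B$, we find $c_0$ equations $g_x(\tau)=g_y(\tau)$ such that the pairs $xy$ used with any one slope $\tau$ form a forest.

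There are at most $(qM^2)^{c_0}$ such systems of equations. Each involves at most $\Delta+1$ slopes, so the values $g_x(\tau)$ in it are independent and uniform. Each system therefore holds with probability $q^{-dc_0}$. So $A$ violates (3) with probability at most $(M^2/q^{d-1})^{c_0}\le(4N)^{1-a}$.

The expected number of violating sets is thus at most $\sum_{a\ge2}N^a(4N)^{1-a}=N/3$. Try all $q^{O(1)}$ polynomials $\pi$ to find one with at most $N/3$ violating sets, and delete one element from each such set. Finally, give the remaining elements distinct polynomials $f_x$. This is possible because $q^D\ge N$. ∎

We also need an expander without short odd cycles. As in [A], it comes from a BCH code. Let $\mathbb L=\mathbb F_{q^{10}}$ and identify $\mathbb F_q^e$ with $\mathbb L^p$. Let $\Gamma$ be the Cayley graph of this additive group with generators
$$(w,w^3,\dots,w^{2p-1}),\qquad w\in\mathbb L^*.$$

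*The graph $\Gamma$ has no closed walk of odd length less than $2p$.* Indeed, cancelling repeated generators in such a walk would leave a nonempty set of fewer than $2p$ distinct nonzero elements $w$ whose odd power sums vanish up to exponent $2p-1$. By squaring, all their power sums with exponents $1,\dots,2p$ vanish. This contradicts the invertibility of a Vandermonde matrix.

The eigenvalues of $\Gamma$ are additive character sums. Weil's bound [LN, Theorem 5.38] states that $|\sum_{w\in\mathbb L}\chi(f(w))|\le(\deg f-1)|\mathbb L|^{1/2}$ when $\chi$ is a nontrivial additive character and $f$ has odd degree. So the nontrivial eigenvalues of $\Gamma$, divided by its degree, have absolute value at most some $\lambda=O(q^{-5})$.

For $W\subseteq\mathbb F_q^e$, put $\mu(W)=|W|/q^e$, and let $\rho_W(v)$ be the fraction of the neighbours of $v$ that lie in $W$. The eigenvalue bound gives
$$\mathbb E_v\big(\rho_W(v)-\mu(W)\big)^2\le\lambda^2\mu(W).\tag{4}$$

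In both proofs below we build, in time $q^{O(1)}$, a graph on the set $V$ of Lemma 9 with independence number at most $2q^{d+e+1}$. Given $t$, take the largest power $q$ of $2^j$ with $2q^{d+e+1}<t$. The graph then has
$$\Omega\big(t^{\beta(d-1)/(d+e+1)}\big)\tag{5}$$
vertices. Since $e$ does not depend on $d$, this exponent tends to $\beta$ as $d\to\infty$.

### 4.2. Proof of Theorem 2

Let $\beta\in(2,3)$ be rational. Put $k=\lceil6/(3-\beta)\rceil$, $M=2k+3k^2$ and $p=8$. By (3), **any two elements of $V$ share at most two blocks.**

Let $H$ now be the graph on $\mathbb F_q^e$ that joins two labels if $\Gamma$ has a walk of length $3$ between them. Since $\Gamma$ has no odd closed walk of length at most $15$, the graph $H$ has no closed walk of length $1$, $3$ or $5$.

Say that a block *supports* a pair $xy$ if it is active, contains $x$ and $y$, and gives them labels adjacent in $H$. The pairs supported by one block contain no triangle and no $5$-cycle. Let $G_0$ be the graph on $V$ formed by all supported pairs.

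A *witness* for an edge $xy$ of $G_0$ is a set $Z\subseteq V\setminus\{x,y\}$ with $1\le|Z|\le3$ such that

- **(W1)** every $z\in Z$ lies in a block that contains $x$ but not $y$, and in a block that contains $y$ but not $x$;
- **(W2)** $c(Z\cup\{x,y\})-c(\{x,y\})\ge3|Z|$.

Let $G$ consist of the edges of $G_0$ that have no witness. It can be computed in time $q^{O(1)}$.

**Lemma 10.** *The graph $G$ is $K_5$-free.*

*Proof.* We first prove a claim.

*Claim. Let $xx'z$ be a triangle of $G$. Suppose that $x$ and $x'$ share two blocks $B_1$ and $B_2$, and that $B_1$ supports $xx'$. Then $B_2$ supports $zx$ or $zx'$. In particular, $z\in B_2$.*

Suppose some block $B$ contains $z$ and $x'$ but not $x$. Then $B\notin\{B_1,B_2\}$. Since $z$ and $x'$ share at most two blocks, one of $B_1,B_2$ omits $z$. So $\{x'\}$ satisfies (W1) for the edge $xz$. It also satisfies (W2), because the three blocks $B,B_1,B_2$ contain $x'$ and meet $\{x,z\}$. This is impossible, since $xz$ is an edge of $G$.

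By symmetry, every block containing $z$ and one of $x,x'$ contains both, and so it is $B_1$ or $B_2$. The block $B_1$ cannot support all three edges of the triangle. This proves the claim.

Now let $A$ be a clique of size $5$ in $G$.

Suppose first that two vertices of $A$ share two blocks. By the claim, $A$ is contained in a block $B_2$. The pairs in $A$ supported by $B_2$ form a graph with no odd cycle. So there are three vertices $u,u',u''\in A$ among which $B_2$ supports no pair. The edge $uu'$ is then supported by another block. The claim, applied to the triangle $uu'u''$, shows that $B_2$ supports $u''u$ or $u''u'$. This is a contradiction.

Otherwise every two vertices of $A$ share exactly one block, and this block supports them. No block contains three vertices of $A$, since it would support a triangle. Hence $c(A)=10$. For any two vertices $x,y\in A$, the other three satisfy (W1), and $c(A)-c(\{x,y\})=9$. So they form a witness for $xy$, again a contradiction. ∎

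**Lemma 11.** *Let $S\subseteq V$ satisfy $|S|>2q^{d+e+1}$. Then there are nonempty sets $S_1,S_2\subseteq S$ and a set $\mathcal C$ of at most two blocks such that*

1. *every element of $S_1$ is adjacent in $G_0$ to every element of $S_2$;*
2. *every block in $\mathcal C$ contains $S_1\cup S_2$;*
3. *every block outside $\mathcal C$ contains at most $4q^{-2}|S_i|$ elements of $S_i$, for $i=1,2$.*

*Proof.* Lemma 4 with $m=1$ gives an active block $B_0$ and a set $U_0\subseteq S\cap B_0$ of at least $q^{e-2}$ elements with distinct labels in $B_0$.

If some other block $B_1$ contains more than $q^{-2}|U_0|$ elements of $U_0$, put $U=U_0\cap B_1$ and $\mathcal C=\{B_0,B_1\}$. Any third block then contains at most one element of $U$. If there is no such $B_1$, put $U=U_0$ and $\mathcal C=\{B_0\}$. In both cases $|U|\ge q^{e-4}$, and every block outside $\mathcal C$ contains at most $q^{-2}|U|$ elements of $U$.

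Identify each element of $U$ with its label in $B_0$, and write $\mu=\mu(U)\ge q^{-4}$. Summing over all blocks, define
$$\Psi(v)=\sum_B\big(\rho_{U\cap B}(v)-\mu(U\cap B)\big)^2 .$$
Each element lies in $q$ blocks, so (4) gives $\mathbb E_v\Psi(v)\le\lambda^2q\mu=O(q^{-9}\mu)$.

Call $v$ *good* if $\Psi(v)\le q^{-4}\mu^2$. Since $q^{-4}\mu^2\ge q^{-8}\mu$, Markov's inequality shows that all but an $O(1/q)$ fraction of the vertices of $\Gamma$ are good. As $\Gamma$ is regular, it has an edge $v_1v_2$ with both ends good.

Let $S_i$ be the set of elements of $U$ whose labels are neighbours of $v_i$ in $\Gamma$. Properties 1 and 2 are immediate. Since $v_i$ is good, we have $\rho_U(v_i)\ge\mu/2$, and $\rho_{U\cap B}(v_i)\le2q^{-2}\mu$ for every $B\notin\mathcal C$. So $S_i$ is nonempty and property 3 holds. ∎

**Lemma 12.** *We have $\alpha(G)\le2q^{d+e+1}$.*

*Proof.* Suppose that $S$ is a larger independent set, and apply Lemma 11. Every pair $(x,y)\in S_1\times S_2$ is an edge of $G_0$ but not of $G$. Fix a witness $Z(x,y)$ for each such pair.

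Call two vertices *linked* if they share a block outside $\mathcal C$. Every vertex is linked to itself. By (W1) and property 2, every member of $Z(x,y)$ is linked to both $x$ and $y$. By property 3, a fixed vertex is linked to a uniformly random element of $S_i$ with probability at most $4/q$.

Choose $x_1,\dots,x_k\in S_1$ and $y_1,\dots,y_k\in S_2$ independently and uniformly, and put $Z_{ij}=Z(x_i,y_j)$. Fix $i$ and $j$, and let $w$ be one of the samples other than $x_i$ and $y_j$. By independence, $w$ is linked to a member of $Z_{ij}\cup\{x_i,y_j\}$ with probability at most $20/q$. There are at most $2k^3$ such events, so for large $q$ we can fix the samples so that none occurs.

The $2k$ samples are then distinct and lie outside every $Z_{ij}$. The sets $Z_{ij}$ are also pairwise disjoint. Indeed, a vertex of $Z_{ij}\cap Z_{i'j'}$ is linked to both $x_{i'}$ and $y_{j'}$, which forces $i'=i$ and $j'=j$.

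Let $A$ consist of the samples and all the sets $Z_{ij}$, and put $a=\sum_{i,j}|Z_{ij}|$. Then $k^2\le a\le3k^2$ and $|A|=2k+a\le M$. Start from the samples and add the sets $Z_{ij}$ one at a time. By (2) and (W2), we get $c(A)\ge3a$.

On the other hand, (3) gives $c(A)<\beta(2k+a)<6k+\beta a$. Hence $(3-\beta)k^2\le(3-\beta)a<6k$, which contradicts the choice of $k$. ∎

Theorem 2 follows from Lemmas 10 and 12 and from (5), by taking $\beta$ close to $3$ and then $d$ large. ∎

### 4.3. Proof of Theorem 3

Take a rational $\beta$ with $1<\beta<\beta_s$, and put $M=p=s$. Join two elements of $V$ if some active block contains both and gives them labels adjacent in $\Gamma$.

If $W$ is independent in $\Gamma$, then $\rho_W$ vanishes on $W$, and (4) gives $\mu(W)\le\lambda<q^{-2}$. So by Lemma 4 our graph has independence number at most $2q^{d+e+1}$.

To bound the clique number we use Hansel's argument [H]. Let $A$ be a clique of size $a$ with $2\le a\le s$, and consider the blocks $B$ with $|A\cap B|\ge2$. The edges that such a block creates in $A$ form a bipartite graph, because $\Gamma$ has no odd closed walk of length at most $s$. Fix a bipartition of each $A\cap B$, and delete one of its two sides at random, independently for each block.

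At most one vertex of $A$ survives. A vertex that lies in $i$ of these blocks survives with probability $2^{-i}$. So some vertex lies in at least $\lceil\log_2a\rceil$ of them, and removing it from $A$ lowers $c(A)$ by at least that amount.

By induction, a clique $A$ of size $s$ would have $c(A)\ge\sum_{a=2}^s\lceil\log_2a\rceil=\beta_s(s-1)$, which contradicts (3). So the graph is $K_s$-free. Taking $\beta$ close to $\beta_s$ and $d$ large in (5) completes the proof. ∎
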